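\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\isom}{\xrightarrow{\sim}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\R}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\Vh}{\widehat{V}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\BdR}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\DdR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\Dcris}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\Drig}{\mathbf{D}_{\mathrm{rig}}}
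\newcommand{\HH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}

\title[Local $\varepsilon$-isomorphisms over Banach rings]{Local $\varepsilon$-isomorphisms for $(\varphi,\Gamma)$-modules with coefficients in arbitrary Banach rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct local $\varepsilon$-isomorphisms for $(\varphi,\Gamma)$-modules of any rank over the Robba ring with coefficients in any non-archimedean Banach ring in which $p$ is topologically nilpotent. The coefficient ring need not be commutative or noetherian, and it may have mixed or positive characteristic. The isomorphisms are compatible with change of coefficients and with exact sequences, and they specialize to the de Rham $\varepsilon$-isomorphism at every de Rham point. Over pseudorigid spaces on which $2$ is invertible we also prove uniqueness and compatibility with Tate duality. The conjectures of Kato and Nakamura follow in every rank.
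\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Introduction}
Kato's local $\varepsilon$-conjecture \cite{Ka93b} predicts a canonical trivialization of the determinant of Galois cohomology for every family of $p$-adic representations of $G_{\Qp}$. Nakamura \cite{Na17a} extended it to $(\varphi,\Gamma)$-modules. He considers pairs $(B,N)$ of two types. In the first, $N$ is a representation over a commutative complete noetherian semi-local $\Zp$-algebra with finite residue fields. In the second, $N$ is a $(\varphi,\Gamma)$-module over the Robba ring $\R_B$ of a $\Qp$-affinoid algebra. Each pair has a fundamental line $\Delta_B(N)$. Conjecture 3.8 of \cite{Na17a} asks for a unique system of isomorphisms
$$\varepsilon_{B,\zeta}(N):\mathbf 1_B\isom\Delta_B(N),$$
indexed also by a basis $\zeta$ of $\Zp(1)$, which satisfies six conditions:
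\begin{itemize}
\item[(i)] compatibility with base change;
\item[(ii)] multiplicativity in short exact sequences;
\item[(iii)] $\varepsilon_{B,\zeta^a}(N)=\delta_{\det N}(a)\,\varepsilon_{B,\zeta}(N)$ for $a\in\Zp^\times$;
\item[(iv)] compatibility with Tate duality;
\item[(v)] compatibility of the two types of pairs under $\Drig$;
\item[(vi)] at de Rham points, equality with the isomorphism $\varepsilon^{\dR}_{L,\zeta}$ built from the Bloch--Kato maps and Deligne's local constants.
\end{itemize}
The main theorem of \cite{Na17a} is the rank one case, and it has consequences for trianguline modules. For Galois representations, the rank one case is due to Kato (see also \cite{Ve13}), twists of crystalline representations are treated in \cite{BB08}, \cite{LVZ15}, \cite{BV19}, and the rank two case in \cite{Na17b}, \cite{RJ18}. Ishida and Nakamura \cite{IN23} reduce the conjecture for the cyclotomic deformation of a de Rham module to the case of its $p$-adic differential equation. A Lubin--Tate analogue in rank one is proved in \cite{MSVW24}.

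Two important kinds of coefficients lie outside this conjecture. Extended eigenvarieties \cite{JN19} are pseudorigid spaces with points of characteristic $p$. Their $(\varphi,\Gamma)$-modules are studied in \cite{Bel24}. Non-ordinary Iwasawa theory along a $p$-adic Lie extension uses the non-commutative Banach completions of a distribution algebra. A version of Nakamura's conjecture for these, modelled on \cite{FK06}, is a hypothesis in \cite{Za17}. The purpose of this article is to construct $\varepsilon$-isomorphisms for all such coefficients at once.

By a \emph{Banach ring} we mean an associative unital ring $A$ which is complete for a non-archimedean submultiplicative norm with $|1|\le1$ and $|p|<1$. Examples are all $\Qp$-Banach algebras, all complete Tate $\Zp$-algebras, Iwasawa algebras of compact $p$-adic Lie groups, and all discrete $\Z/p^n$-algebras. To a $(\varphi,\Gamma)$-module $M$ over $\R_A$ we attach in \S3 an object $\Delta_A(M)$ of Deligne's category of virtual $A$-modules. We complete the group $K_1(A)$ of automorphisms in this category, and call the result $\Vh(A)$. For commutative $A$ there is a determinant functor from $\Vh(A)$ to graded invertible modules, and for affinoid $A$ it sends $\Delta_A(M)$ to Nakamura's fundamental line. Our main theorem is the following.

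\begin{thm}\label{main}
Let $p$ be any prime and fix a basis $\zeta$ of $\Zp(1)$. For every Banach ring $A$ and every $(\varphi,\Gamma)$-module $M$ over $\R_A$ there is an isomorphism
$$\varepsilon_{A,\zeta}(M):\mathbf 1_A\isom\Delta_A(M)$$
in $\Vh(A)$, and these isomorphisms have the following properties.
\begin{itemize}
\item[(1)] They commute with change of coefficients, including change along bimodules $($Definition $\ref{change})$.
\item[(2)] They are multiplicative in short exact sequences.
\item[(3)] If $A$ is a $\Qp$-affinoid algebra and $M$ has rank one, then $\varepsilon_{A,\zeta}(M)$ induces Nakamura's isomorphism.
\item[(4)] If $A=L$ is a finite extension of $\Qp$ and $M$ is de Rham, then $\varepsilon_{L,\zeta}(M)=\varepsilon^{\dR}_{L,\zeta}(M)$.
\end{itemize}
\end{thm}

For instance, let $A$ be a non-commutative $\Qp$-Banach algebra. Then $\varepsilon_{A,\zeta}(M)$ interpolates $\varepsilon^{\dR}_{L,\zeta}(M\otimes_AY)$ for all continuous finite dimensional representations $Y$ of $A$ such that $M\otimes_AY$ is de Rham.

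A \emph{pseudoaffinoid algebra} is a complete commutative Tate ring with a ring of definition formally of finite type over $\Zp$. These are the local models of pseudorigid spaces, and they include the $\Qp$-affinoid algebras. For them we obtain the remaining conditions too.

\begin{thm}\label{second}
\begin{itemize}
\item[(1)] On pseudoaffinoid algebras in which $2$ is invertible, there is a unique system of trivializations of the fundamental lines which satisfies $\mathrm{(i)}$--$\mathrm{(iv)}$ and $\mathrm{(vi)}$. It is already determined by $\mathrm{(i)}$, $\mathrm{(ii)}$ and its values on crystalline modules of rank one.
\item[(2)] Conjecture $3.8$ of \cite{Na17a} holds in every rank and for every $p$.
\end{itemize}
\end{thm}

\begin{rem}
For general Banach rings we prove neither uniqueness nor compatibility with duality. Since $\varepsilon_{A,\zeta}(M)$ is a limit, we also do not claim that it lifts canonically to the uncompleted category of virtual modules. The completion has no effect on graded invertible modules over commutative rings.
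\end{rem}

\begin{rem}
The construction rests on an observation of Cherbonnier and Colmez \cite{CC98}: on a summand $(1+\pi)^a\varphi^n(M)$ of $M^{\psi=0}$, a suitable element of $\Gamma$ acts almost as multiplication by $1+\pi$ acts on $M$. Limits over these summands occur in \cite{Co10}, and Nakamura \cite{Na17b} proposed to define $\varepsilon$-isomorphisms by one such limit, a multivariable convolution. We take a limit of determinants of Fredholm operators instead. This uses no exterior powers, so it needs no commutativity. It is close in spirit to the $\varepsilon$-lines of \cite{BBE02}. The formalism of \S2 adapts Serre's theory \cite{Se62} and the perturbation vectors of Carey and Pincus \cite{CP99}. In the de Rham comparison we use Brauer induction as Deligne does in \cite{De73}, and then Kato's explicit reciprocity law for Lubin--Tate groups.
\end{rem}

\subsection{Structure of the paper}
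In \S2 we set up determinants of Fredholm operators over a Banach ring. In \S3 we show that the Herr complex is perfect and define $\Delta_A(M)$. In \S4 we construct $\varepsilon_{A,\zeta}(M)$ and prove (1), (2), (3) of Theorem \ref{main}. Property (4) is proved in \S5 and Theorem \ref{second} in \S6. The appendix contains a relation between periods which is used in \S5.

\subsection{Notation}
References to \cite{Na17a} follow the numbering of its arXiv version. We use its conventions for graded lines and for local class field theory. Put $\Gamma=\mathrm{Gal}(\Qp(\mu_{p^\infty})/\Qp)$, let $\chi$ be the cyclotomic character, and let $\Sigma\subseteq\Gamma$ be the $p$-power torsion subgroup. Fix $\gamma\in\Gamma$ which generates $\Gamma/\Sigma$ topologically, with $\log\chi(\gamma)=-p/(p-1)$ if $p$ is odd and $\chi(\gamma)=\exp(-4)$ if $p=2$. For $n\ge2$, let $m_n$ be the order of $(\Z/p^n)^\times/\chi(\Sigma)$. Then
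\begin{equation}\label{gamma}
\chi(\gamma^{m_n})=\exp(-p^n),\qquad m_{n+1}=pm_n .
\end{equation}
Modules are right modules, and $L$ denotes a finite extension of $\Qp$ in $\Qpb$.

\section{Determinants of Fredholm operators over Banach rings}

\subsection{Determinant functor}
The condition $|p|<1$ only expresses that $p$ is topologically nilpotent. Indeed, if $|p^k|\le Cc^k$ with $c<1$, then $\inf\{\max_k c^k|a_k|: a=\sum p^ka_k\}$ is an equivalent norm for which $|p|\le c$.

\begin{defn}\label{change}
A \emph{change of coefficients} from $A$ to $B$ is an $(A,B)$-bimodule $Y$, finite projective over $B$, such that the operator norms satisfy $\|a\|_Y\le C\max(|a|^c,|a|^{1/c})$ for some constants $C,c\ge1$ and all $a\in A$. It is \emph{bounded} if one can take $c=1$.
\end{defn}

We norm a Tate ring so that a pseudo-uniformizer is multiplicative. Every continuous homomorphism from it to a Banach ring $B$ is then a change of coefficients, with $Y=B$.

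Let $V(A)$ be the Picard groupoid of virtual finite projective $A$-modules (\cite{De87}, \cite[\S1.2]{FK06}). It has $\pi_0=K_0(A)$ and $\pi_1=K_1(A)$, and it receives the determinant functor $\Det$ on perfect complexes. We write $\boxtimes$ for its product and $[P]$ for the class of a module $P$. For $0<\epsilon<1$, let $K_1(A)_\epsilon$ be the image of $\{a\in A:|a-1|\le\epsilon\}$. Define $\Vh(A)$ by keeping the objects of $V(A)$ and replacing each set $\Hom$ by $\varprojlim_\epsilon \Hom/K_1(A)_\epsilon$. A change of coefficients induces a continuous functor on these groupoids. For commutative $A$ the determinant extends to $\Vh(A)$, since $A^\times$ is complete.

For two sequences of morphisms $x_n,y_n:X_n\to Y_n$ in $\Vh(A)$, write $x_n\sim y_n$ if $y_n^{-1}x_n$ tends to $1$. The topology is defined by subgroups. Hence a sequence $x_n:X\to Y$ with $x_{n+1}\sim x_n$ converges.

For a countable set $S$ and weights $w_s>0$, let $c_0(S,w)$ be the module of families $(a_s)$ with $|a_s|w_s\to0$. Let $\BB(A)$ be the category of images of bounded idempotents on such modules, with bounded $A$-linear maps. A map has \emph{finite rank} if it factors through some $A^n$, and it is \emph{compact} if it is a limit of such maps in operator norm. We write $F\equiv F'$ if $F-F'$ is compact. The letters $P,Q$ denote finite projective modules.

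\begin{lemma}\label{det}
Let $E\in\BB(A)$, and let $v:E\oplus P\to E\oplus Q$ be an isomorphism with $v_{EE}\equiv1$. Then $v$ has a determinant $\det(v):[P]\isom[Q]$ in $\Vh(A)$, which is the usual one if $E$ is finite projective. It is continuous in $v$, multiplicative for compositions and for block triangular maps, invariant under isomorphisms of $E$, and compatible with bounded changes of coefficients.
\end{lemma}

\begin{proof}
Add the identity of a complement, so that $E=c_0(S,w)$. For finite $S'\subset S$, replace the rows of $v$ indexed by $S\setminus S'$ by those of the identity. The resulting maps tend to $v$, so they are invertible for large $S'$. Each of them restricts to an isomorphism $A^{S'}\oplus P\to A^{S'}\oplus Q$ and induces the identity on the quotient. Thus each gives an isomorphism $[P]\to[Q]$.

By Gaussian elimination, a finite matrix within $\epsilon$ of $1$ for a weighted norm has its class in $K_1(A)_\epsilon$, whatever its size. Hence our isomorphisms converge, and the limit $\det(v)$ is continuous in $v$. Multiplicativity and base change pass to the limit.

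It remains to show that $\det(v)$ does not depend on the complement and the basis. By continuity we may assume $v_{EE}=1+\alpha\beta$ with $\beta:E\to A^n$ and $\alpha:A^n\to E$. Consider
$$\begin{pmatrix}1&\alpha&v_{EP}\\-\beta&1&0\\v_{QE}&0&v_{QP}\end{pmatrix}:E\oplus A^n\oplus P\to E\oplus A^n\oplus Q .$$
Eliminating the second diagonal block gives $v$. Eliminating the first gives an isomorphism $A^n\oplus P\to A^n\oplus Q$ whose definition involves no basis of $E$. Elimination does not change the determinant, which proves the claim.
\end{proof}

\subsection{Fredholm operators}
Suppose that $a:E\to E'$ has a right inverse $s$ modulo compact maps. Multiplying $s$ by an automorphism close to $1$, we can arrange $as=1-\alpha\beta$ with $\alpha:P\to E'$. Then
\begin{equation}\label{split}
(a,\alpha):E\oplus P\to E'\quad\text{is split surjective.}
\end{equation}
Call $F\in\End(E)$ \emph{Fredholm} if it is invertible modulo compact maps. Such an $F$ also has a left inverse modulo maps of finite rank. So the identity of $Q=\ker(F,\alpha)$ has finite rank, and $Q$ is finite projective. It follows that the complex $[E\xrightarrow{F}E]$, placed in degrees $0,1$, is homotopy equivalent in $\BB(A)$ to $[Q\to P]$. We denote its determinant by $d(F)$.

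It also follows that $F$ has a \emph{stabilization}, by which we mean an isomorphism $\widetilde F:E\oplus P\to E\oplus Q$ with $\widetilde F_{EE}=F$. The acyclic complex defined by $\widetilde F$ has a filtration with graded pieces $Q[-1]$, $[E\to E]$ and $P$. This gives $d(F)\cong[Q]\boxtimes[P]^{-1}$.

Let $F\equiv F'$ be Fredholm and choose stabilizations. Lemma \ref{det} applies to
$$(\widetilde F'\oplus1_Q)^{-1}(\widetilde F\oplus1_{Q'}):E\oplus P\oplus Q'\to E\oplus P'\oplus Q$$
and yields a \emph{perturbation isomorphism} $d(F)\isom d(F')$.

\begin{lemma}\label{pert}
Perturbation isomorphisms are independent of the stabilizations and transitive. They are compatible with isomorphisms of $E$, with block triangular decompositions and with bounded changes of coefficients. If $E$ is finite projective, they are the identity of $[E]\boxtimes[E]^{-1}$.
\end{lemma}

\begin{proof}
The last assertion holds by definition. Since $\det$ is multiplicative, the first assertion follows if any two stabilizations of the same $F$ give the identity of $d(F)$. We may assume $E=c_0(S,w)$. Let $G$ be an inverse of $F$ modulo compact maps. On the span $E_0$ of a suitable cofinite set of basis vectors, the compression of $GF$ is close to $1$. So $F$ maps $E_0$ isomorphically onto a direct summand, whose complement is finite projective. Both stabilizations contain this invertible block, and eliminating it reduces us to finite projective modules, where the claim holds by definition. The compatibilities follow from Lemma \ref{det}, since stabilizations can be transported, base changed and assembled into triangular matrices.
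\end{proof}

We need two more operations.

\emph{Elimination.} Let $F$ act on $E_1\oplus E_2$, and suppose that $F_{22}$ is unipotent triangular for a given finite decomposition of $E_2$. Put $F^\flat=F_{11}-F_{12}F_{22}^{-1}F_{21}$. There is a homotopy equivalence from $[E_1\xrightarrow{F^\flat}E_1]$ to the complex of $F$ which is the inclusion in degree $1$. Hence $d(F)\cong d(F^\flat)$. This commutes with perturbations among operators of the same shape. Indeed, $F$ is obtained from $F^\flat\oplus1$ by multiplying by unipotent triangular matrices. A perturbation changes these by unipotent triangular matrices $\equiv1$, which have determinant $1$.

\emph{Limits.} Let $F_n\to F$ in norm, with $F$ Fredholm. For large $n$ there are stabilizations $\widetilde F_n\to\widetilde F$ with fixed $P,Q$, for example $\widetilde F+(F_n-F)$. They give isomorphisms $\beta_n:d(F_n)\isom d(F)$. By continuity of $\det$, the sequence $\beta_n$ is well defined up to $\sim$, and up to $\sim$ it commutes with perturbation isomorphisms between convergent sequences. It also commutes up to $\sim$ with triangular decompositions, elimination and bounded changes of coefficients, since these produce convergent sequences of stabilizations.

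\subsection{The index of an automorphism}
Let $\CC(A)$ be the idempotent completion of the quotient of $\BB(A)$ by the compact maps. Its groups of morphisms carry the quotient topology. A \emph{presentation} of $Z\in\CC(A)$ is a module $E\in\BB(A)$ with morphisms $i:Z\to E$ and $q:E\to Z$ such that $qi=1$. A \emph{lift} of $f\in\mathrm{Aut}(Z)$ is an operator on $E$ which represents $ifq+1-iq$. It is Fredholm.

\begin{prop}\label{index}
The object $\lambda(Z,f):=d(F)$ is independent of the presentation and of the lift $F$ up to canonical isomorphism. It is functorial for isomorphisms of pairs $(Z,f)$ and commutes with bounded changes of coefficients. Moreover, there are the following isomorphisms.
\begin{itemize}
\item[(a)] If $f$ induces automorphisms of a direct summand $Z'$ and of $Z/Z'$, then $\lambda(Z,f)\cong\lambda(Z',f)\boxtimes\lambda(Z/Z',f)$.
\item[(b)] If $Z=\bigoplus_{j\in\Z/m}Z_j$, if $U$ maps $Z_j$ to $Z_{j+1}$, and if $1-U$ is invertible, then $\lambda(Z,1-U)\cong\lambda(Z_0,1-U^m)$. This is transitive under refinement of the grading, and compatible with $\mathrm{(a)}$.
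\item[(c)] If $f_n\to f$ in $\mathrm{Aut}(Z)$, there are isomorphisms $\beta_n:\lambda(Z,f_n)\isom\lambda(Z,f)$ for large $n$. Up to $\sim$, they are well defined and compatible with $\mathrm{(a)}$ and $\mathrm{(b)}$.
\end{itemize}
All three are compatible with isomorphisms and with bounded changes of coefficients, up to $\sim$ in the case of $\mathrm{(c)}$.
\end{prop}

\begin{proof}
Independence of the lift is Lemma \ref{pert}. Enlarging $E$ by a summand on which $F=1$ changes nothing. Given two presentations, put $g=i'q$ and $g'=iq'$. The automorphism
\begin{equation}\label{rot}
\begin{pmatrix}1-g'g&-g'\\g&1-gg'\end{pmatrix}
=\begin{pmatrix}1&0\\g&1\end{pmatrix}\begin{pmatrix}1&-g'\\0&1\end{pmatrix}\begin{pmatrix}1&0\\g&1\end{pmatrix}
\end{equation}
of $E\oplus E'$ carries the first presentation to the second. The right hand side shows that it lifts to an automorphism in $\BB(A)$. Transport along such a lift, followed by perturbation, identifies the two determinants.

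To see that this is canonical, we must show that an automorphism $w$ of $E$ in $\BB(A)$ with $wi=i$ and $qw=q$ acts trivially on $d(F)$. Consider the group of automorphisms of $E\oplus E$ which commute with $F\oplus1$ modulo compact maps. It acts on $d(F\oplus1)$ through a homomorphism to an abelian group. By Lemma \ref{det}, automorphisms $\equiv1$ act trivially. Clearly $1\oplus w$ acts trivially. Let $v$ be an invertible lift of (\ref{rot}) for $g=g'=1-iq$. Then $v$ belongs to our group, and $v(w\oplus1)v^{-1}\equiv1\oplus w$. So $w\oplus1$ acts trivially, as required.

For (a), choose a splitting, take the sum of two presentations and use a triangular lift. Two splittings differ by a unipotent triangular automorphism in $\BB(A)$, so they give the same result. For (b), take a presentation $E_j$ of each $Z_j$. Represent $U:Z_j\to Z_{j+1}$, extended by zero, by a map $\widehat U:E_j\to E_{j+1}$. Then $1-\widehat U$ is a lift of $1-U$, and eliminating $\bigoplus_{j\ne0}E_j$ leaves $1-\widehat U^m$ on $E_0$. Transitivity holds because elimination can be done in stages. Compatibility with (a) is seen by taking each $\widehat U$ triangular. For (c), choose convergent lifts. The remaining compatibilities were checked in \S2.2.
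\end{proof}

\begin{prop}\label{square}
Let $a:X_0\to X_1$ be a map in $\BB(A)$ which is split surjective in $\CC(A)$, with kernel $Z$. Let $g$ be an endomorphism of the complex $X=[X_0\to X_1]$ which is invertible on $Z$. Then $C=\mathrm{Cone}(g)[-1]$ is homotopy equivalent in $\BB(A)$ to a complex of finite projective modules in degrees $[0,2]$, and
$$\Det(C)\cong\lambda(Z,g)$$
canonically. This is compatible with bounded changes of coefficients and with termwise split exact sequences.
\end{prop}

\begin{proof}
Choose $\alpha:P\to X_1$ as in (\ref{split}), and put $X'=[X_0\oplus P\to X_1]$. Since $P$ is projective, $g$ extends to an endomorphism $g'$ of $X'$. The complex $X'$ is homotopy equivalent to $E=\ker(a,\alpha)$, and $E$ is a presentation of $Z$ with lift $g'|_E$. The exact sequence $0\to X\to X'\to P\to0$ now gives the first assertion. It also gives $\Det(C)\cong d(g'|_E)$, after cancelling $[P]\boxtimes[P]^{-1}$.

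Two choices $(P_1,\alpha_1,g_1')$ and $(P_2,\alpha_2,g_2')$ are both contained in the choice given by $P_1\oplus P_2$. Its kernel is an extension of $P_2$ by the first kernel, and of $P_1$ by the second. So Lemma \ref{pert} shows that the isomorphism does not depend on the choice. Base change is clear. For an exact sequence, choose $P$ for the subcomplex and for the quotient, and use their sum in the middle. The three kernels then form a split exact sequence, and Proposition \ref{index} (a) applies.
\end{proof}

\section{Cohomology and fundamental lines of $(\varphi,\Gamma)$-modules}

\subsection{Cohomology of $(\varphi,\Gamma)$-modules}
Let $I=[\rho,\tau]\subset(0,1)$ with $\rho^{p-1}>|p|$. Let $\R_A^I$ be the ring of series $\sum_{i\in\Z}a_i\pi^i$ in a central variable $\pi=\pi_\zeta$ such that $|a_i|\max(\rho^i,\tau^i)\to0$. We write $\R_A^\sigma$ when $I=\{\sigma\}$. The Robba ring is $\R_A=\varinjlim_\rho\varprojlim_\tau\R_A^{[\rho,\tau]}$.

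The usual formulae $g(\pi)=(1+\pi)^{\chi(g)}-1$ and $\varphi(\pi)=(1+\pi)^p-1$ define an isometric action of $\Gamma$ on $\R_A^I$ and a map $\varphi:\R_A^I\to\R_A^{I^{1/p}}$. The operator norm of $g-1$ is at most $|g(\pi)/\pi-1|$, which tends to $0$ as $g\to1$. Since $|\varphi(\pi)/\pi^p-1|<1$, the elements $\pi^i\varphi(\pi)^k$ with $0\le i<p$ and $k\in\Z$ form an orthogonal basis. So $\R_A^{I^{1/p}}=\bigoplus_{0\le i<p}(1+\pi)^i\varphi(\R_A^I)$.

\begin{defn}
A \emph{$(\varphi,\Gamma)$-module} $M$ over $\R_A$ is a system of finite projective $\R_A^I$-modules $M^I$, for closed $I\subset[\rho_0,1)$, compatible with restriction. It is equipped with compatible isomorphisms $\varphi^*M^I\cong M^{I^{1/p}}$ and with continuous semilinear actions of $\Gamma$ commuting with them. We are free to increase $\rho_0$.
\end{defn}

A finite projective module over $\varprojlim_\tau\R_A^{[\rho_0,\tau]}$ with such structures gives an example. For affinoid $A$ these are all the examples \cite[Proposition 2.2.7]{KPX14}. For pseudoaffinoid $A$ we recover the projective modules of \cite{Bel24}, and for a discrete $\Z/p^n$-algebra the \'etale $(\varphi,\Gamma)$-modules over $A((\pi))$. We also write $M$ for $\varinjlim_\rho\varprojlim_\tau M^{[\rho,\tau]}$, and we define $\psi$ as usual.

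The element $c=1$ (for odd $p$) or $c=-1/\pi$ (for $p=2$) has $\Tr_\Sigma(c)=1$. Hence $x\mapsto\Tr_\Sigma(cx)$ is a projector onto the $\Sigma$-invariants. So $M^{I,\Sigma}$ lies in $\BB(A)$, and taking $\Sigma$-invariants preserves the exact sequences below.

Put $b_n=p^{-n}(1-\exp(-p^n))$ and
$$U_n=(1+\pi)^{b_n}\gamma^{m_n},\qquad U_\infty=1+\pi .$$
Write $M^I$ as the image of an idempotent matrix $e$. Then $\gamma^{m_n}$ acts by $x\mapsto G_n\gamma^{m_n}(x)$ with matrices $G_n\to e$. As $b_n\to1$, it follows that $U_n\to U_\infty$ in operator norm on $M^J$, uniformly for $J\subseteq I$. In particular $1-U_n$ is invertible there for large $n$. We have
\begin{equation}\label{decomp}
(M^{J^{1/p^n}})^{\psi=0}=\bigoplus_{a\in(\Z/p^n)^\times}(1+\pi)^a\varphi^n(M^J).
\end{equation}
After taking $\Sigma$-invariants there are $m_n$ summands, and $\gamma$ permutes them cyclically. We identify one of them with $M^J$ by
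\begin{equation}\label{summand}
x\mapsto\Tr_\Sigma\big((1+\pi)^{-1}\varphi^n(x)\big).
\end{equation}
By (\ref{gamma}), $\gamma^{m_n}$ acts on this summand as $U_n$.

Let $C(M)$ be the Herr complex, that is, the total complex of $\varphi-1$ and $1-\gamma$ on $M^\Sigma$. We identify it with the complex of \cite{Na17a}, which uses $\gamma-1$, by the sign change which is the identity in degree $0$. For $I=[\rho,\tau]$ with $\tau\ge\rho^{1/p}$, define $C^I_\varphi(M)$ and $C^I_\psi(M)$ in the same way from the maps
$$\varphi-1:M^I\to M^{[\rho^{1/p},\tau]},\qquad\psi-1:M^I\to M^{[\rho,\tau^p]}.$$

\begin{lemma}\label{annulus}
For $\rho$ close to $1$, restriction and the map $(\id,-\psi)$ give isomorphisms $C(M)\cong C_\varphi^I(M)\cong C^I_\psi(M)$ in the derived category.
\end{lemma}

\begin{proof}
By (\ref{decomp}), $1-\gamma$ is invertible on $(M^{J^{1/p^n}})^{\Sigma,\psi=0}$ for all $J\subseteq[\rho_0,\rho_0^{1/p}]$ and all large $n$. The exact sequences
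$$0\to M^{[\rho,\tau]}\to M^{[\rho,\sigma]}\oplus M^{[\sigma,\tau]}\to M^\sigma\to0$$
extend this to all intervals close to $1$. Hence $C_\varphi^I(M)\cong C_\psi^I(M)$.

Let $\tau\le\tau'\le\tau^{1/p}$, and restrict the two-term complex of $\varphi-1$ from $[\rho,\tau']$ to $[\rho,\tau]$. This map is injective. Both terms of its cokernel are $M^\tau/M^{[\tau,\tau']}$, and $\varphi$ induces zero between them. So the cokernel is acyclic. The same argument with $\psi$ applies to the left end of $I$. Thus all restriction maps between the $C^I_\varphi(M)$ are quasi-isomorphisms. They have dense image, so $\varprojlim^1_\tau$ vanishes on the terms, and we may pass to $\varinjlim_\rho\varprojlim_\tau$.
\end{proof}

Let $\mathrm{pr}_+$ be the projection of $\R_A^I$ onto the non-negative powers of $\pi$. It commutes modulo compact maps with the following operators.
\begin{itemize}
\item Left multiplications, because Laurent polynomials are dense.
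\item Elements $g\in\Gamma$. Indeed $g$ preserves power series, and $|\mathrm{pr}_+g(\pi^{-k})|\le1$ while $|\pi^{-k}|\to\infty$.
\item The map $\varphi$, which preserves both power series and series in negative powers. Hence also $\psi$, which is a component of the inverse of $\bigoplus_i(1+\pi)^i\varphi$.
\end{itemize}
Therefore $M^I=M^I_+\oplus M^I_-$ in $\CC(A)$. This decomposition is independent of the embedding of $M^I$ in a free module, and it is respected by $\varphi,\psi,\Gamma,\pi$ and by all linear maps. For $\rho<\sigma$, a comparison of weights shows that $M^{[\rho,\sigma]}\to M^\sigma$ is an isomorphism on the $+$ part and zero on the $-$ part. For $M^{[\rho,\sigma]}\to M^\rho$ it is the other way round.

\begin{prop}\label{herr}
The complex $C(M)$ is perfect of amplitude $[0,2]$ and commutes with bounded changes of coefficients. For $\sigma$ close to $1$ there is a canonical isomorphism
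$$\Det C(M)\cong\lambda\big((M_+^\sigma)^{\Sigma,\psi=0},1-\gamma\big).$$
\end{prop}

\begin{proof}
Take $I=[\rho,\sigma]$ with $\rho=\sigma^p$. In $\CC(A)$, the map $\psi-1:M^I\to M^\rho$ is
$$\psi\oplus(-1):M^\sigma_+\oplus M^\rho_-\to M_+^\rho\oplus M_-^\rho .$$
It has the $\Gamma$-equivariant section $\varphi\oplus(-1)$ and the kernel $(M^\sigma_+)^{\psi=0}$. Take $\Sigma$-invariants. We saw above that $1-\gamma$ is then invertible on the kernel. Apply Proposition \ref{square} and Lemma \ref{annulus}.
\end{proof}

\subsection{Fundamental lines}
We first explain why a change of radius is a change of coefficients. Let $c\ge1$. Working at radius $\sigma^{1/c}$ for the norm $|\cdot|$ is the same as working at radius $\sigma$ for $|\cdot|^c$: the modules, bounded maps and compact maps coincide. Let $A_c$ be $A$ with the norm $\max(|\cdot|,|\cdot|^c)$. Then
$$\R_{A_c}^{[\rho,\tau]}=\R_A^{[\rho,\tau^{1/c}]},\qquad\Vh(A_c)=\Vh(A).$$
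So $M$ is also a $(\varphi,\Gamma)$-module over $\R_{A_c}$, with the same Herr complex. The identity maps from $A_c$ to $(A,|\cdot|)$ and to $(A,|\cdot|^c)$ are bounded. Base change along both gives
\begin{equation}\label{radius}
\lambda(M_+^\sigma,1-U_n)\cong\lambda(M_+^{\sigma^{1/c}},1-U_n)
\end{equation}
for $n=\infty$ and for all large $n$. These isomorphisms are transitive, as one sees by base change from $A_{cc'}$.

\begin{defn}
Put
$$\Delta_{A,1}(M)=\Det C(M),\qquad\Delta_{A,2}(M)=\lambda(M^\sigma_+,-\pi)^{-1},$$
and $\Delta_A(M)=\Delta_{A,1}(M)\boxtimes\Delta_{A,2}(M)$. Since $-\pi=1-U_\infty$, this is independent of $\sigma$ by (\ref{radius}).
\end{defn}

These objects are multiplicative in exact sequences and commute with bounded changes of coefficients.

\begin{rem}\label{holder}
Any change of coefficients $Y$ reduces to bounded ones. Let $A'$ be $A$ with the norm $\max(|a|,\|a\|_Y)$. Then $A'\to A$ is bounded, and $Y$ is bounded over $A'$. With $c$ as in Definition \ref{change}, there are continuous inclusions
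$$\R_A^{[\rho^c,\tau^{1/c}]}\subseteq\R_{A'}^{[\rho,\tau]}\subseteq\R_A^{[\rho,\tau]}.$$
So $A'\to A$ induces equivalences on $(\varphi,\Gamma)$-modules and on $\Vh$.
\end{rem}

Now let $A$ be a pseudoaffinoid algebra in which $2$ is invertible, or a finite commutative ring. Then $\det M\cong\R_A(\delta)\otimes_A\LL$ for a character $\delta=\delta_{\det M}$ of $\Qp^\times$ and an invertible module $\LL$. This is proved in \cite{KPX14} and \cite{Bel24}, and for finite rings it is class field theory. As in \cite{Na17a}, let $\LL_A(M)\cong\LL$ be the submodule of $\det M$ on which $\varphi$ and $\Gamma$ act through $\delta$.

\begin{lemma}\label{line}
For such $A$, the graded line attached to $\Delta_{A,2}(M)$ is canonically $(\LL_A(M),\mathrm{rk}\,M)$, compatibly with base change and exact sequences.
\end{lemma}

\begin{proof}
Suppose that $M^I$ has a basis $e_1,\dots,e_r$ whose exterior product generates $\LL_A(M)$. For $\sigma\in I$, the module of power series in this basis is a presentation of $M_+^\sigma$. On it $-\pi$ is injective with cokernel $\bigoplus e_iA$. So $\Delta_{A,2}(M)$ is identified with $\det(\bigoplus e_iA)=\LL_A(M)$, compatibly with (\ref{radius}).

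A second such basis differs from the first by some $g\in\mathrm{SL}_r(\R_A^I)$. The identification changes by the value at $g$ of a homomorphism $\varinjlim_r\mathrm{GL}_r(\R^\sigma_A)\to A^\times$. We check that this value is $1$ in each local artinian quotient of $A$. Choose $\sigma$ outside the divisible hull of the value group of the residue field. Then $\R^\sigma$ over this quotient is a local ring. So $g$ is a product of elementary matrices there, and the value is $1$.

Such bases exist for finite local $A$. For pseudoaffinoid $A$ they exist on the members of a rational covering. Indeed, $\R_k^I$ is a principal ideal domain for every complete residue field $k$, and a basis over $k$ can be approximated on a neighbourhood. The local identifications glue. The compatibilities are seen by using adapted bases.
\end{proof}

\section{The $\varepsilon$-isomorphism}

\subsection{Construction of the $\varepsilon$-isomorphism}
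Fix $\sigma\ge\rho_0$ and put $\sigma_n=\sigma^{1/p^n}$. For large $n$ and for $n=\infty$, put
$$\lambda_n=\lambda(M_+^\sigma,1-U_n).$$
Apply Proposition \ref{herr} at radius $\sigma_n$. Then apply Proposition \ref{index} (b) to the decomposition (\ref{decomp}), with the summand (\ref{summand}) as $Z_0$. We obtain
$$\alpha_n:\Delta_{A,1}(M)\isom\lambda_n .$$
Since $U_n\to U_\infty$, Proposition \ref{index} (c) gives $\beta_n:\lambda_n\isom\lambda_\infty$.

The sequence $\beta_n\alpha_n$ must be normalized by Frobenius. For large $n$ and for $n=\infty$, the operator $U_n$ permutes cyclically the summands of
$$M_+^{\sigma_1}=\bigoplus_{i\in\Z/p}(1+\pi)^i\varphi(M_+^\sigma),$$
and $U_n^p\varphi=\varphi U_{n+1}$. So (\ref{radius}) and Proposition \ref{index} (b) give
$$\Phi_n:\lambda_n\isom\lambda(M_+^{\sigma_1},1-U_n)\isom\lambda_{n+1}.$$
In particular $\Phi_\infty$ is an automorphism of $\lambda_\infty$.

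\begin{prop}\label{limit}
The sequence $\Phi_\infty^{-n}\beta_n\alpha_n:\Delta_{A,1}(M)\to\lambda_\infty$ converges.
\end{prop}

\begin{proof}
Let $\alpha_n'$ be defined like $\alpha_n$, with $\sigma_1$ in place of $\sigma$. Both are base changes of the map $\alpha_n$ for the ring $A_p$. So the first arrow in $\Phi_n$ carries $\alpha_n$ to $\alpha_n'$. Next, $\alpha_n'$ and $\alpha_{n+1}$ both start from Proposition \ref{herr} at radius $\sigma_{n+1}$, and the decomposition used for $\alpha_{n+1}$ refines the one used for $\alpha'_n$. By transitivity in Proposition \ref{index} (b), the second arrow carries $\alpha_n'$ to $\alpha_{n+1}$. Thus $\alpha_{n+1}=\Phi_n\alpha_n$.

The convergence $U_n\to U_\infty$ also holds over $A_p$, and the decomposition of $M_+^{\sigma_1}$ does not depend on $n$. So Proposition \ref{index} (c) gives $\beta_{n+1}\Phi_n\sim\Phi_\infty\beta_n$. Therefore
$$\Phi_\infty^{-n-1}\beta_{n+1}\alpha_{n+1}=\Phi_\infty^{-n-1}\beta_{n+1}\Phi_n\alpha_n\sim\Phi_\infty^{-n}\beta_n\alpha_n .\qedhere$$
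\end{proof}

\begin{defn}
Let $\Theta(M):\Delta_{A,1}(M)^{-1}\isom\lambda_\infty^{-1}=\Delta_{A,2}(M)$ be induced by the limit in Proposition \ref{limit}. We define
$$\varepsilon_{A,\zeta}(M):\mathbf 1_A\isom\Delta_{A,1}(M)\boxtimes\Delta_{A,1}(M)^{-1}\xrightarrow{\id\boxtimes\Theta(M)}\Delta_A(M).$$
\end{defn}

\subsection{Verification of the properties (1), (2), (3)}
For fixed $\sigma$, the maps $\alpha_n$ and $\Phi_\infty$ are compatible with isomorphisms, with bounded changes of coefficients and with exact sequences. Here we use that an exact sequence of $(\varphi,\Gamma)$-modules splits over each $\R_A^I$. The same holds for $\beta_n$ up to $\sim$, hence exactly for the limit. Applying this to the two base changes from $A_c$, we see that $\varepsilon_{A,\zeta}(M)$ is independent of $\sigma$. Together with Remark \ref{holder}, this proves (1) and (2) of Theorem \ref{main}.

\begin{prop}\label{rankone}
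If $A$ is a $\Qp$-affinoid algebra and $M$ has rank one, then $\varepsilon_{A,\zeta}(M)$ induces the isomorphism of \cite[\S4.1]{Na17a}.
\end{prop}

\begin{proof}
Locally $M$ is pulled back from the space of characters of $\Qp^\times$, which is reduced. So it suffices to treat $M=\R_L\mathbf e_\delta$ with $\delta(p)$ outside a countable set. Let $\R^+_s$ be the ring of power series converging on $|\pi|\le s$. On $\R_{\sigma_n}^+$ the map $\varphi$, followed by restriction, is compact. On the quotients by power series, $\psi$ is compact. By Riesz theory \cite{Se62} we may therefore assume, for all $n$, that $1-\varphi$ is bijective on $\R^+_{\sigma_n}\mathbf e_\delta$, and that $\psi-1:M^{[\sigma_{n-1},\sigma_n]}\to M^{\sigma_{n-1}}$ is bijective modulo power series. We also assume $\delta(p)\notin p^{\Z}$.

There is then a power series $x$, convergent on the open disc, with $(1-\varphi)x=(1+\pi)^{-1}\mathbf e_\delta$. It satisfies $\psi x=x$. By \cite[Lemma 4.10]{Na17a} and the discussion before it, Nakamura's map $\HH^1\to L\mathbf e_\delta$ sends
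$$\Big[\tfrac{p-1}{p}\log\chi(\gamma)\,|\Sigma|^{-1}\Tr_\Sigma x,\,0\Big]=[-\Tr_\Sigma x,0]$$
to $\delta(-1)\delta^{-1}(-1)\mathbf e_\delta=\mathbf e_\delta$. In our complex, which uses $1-\gamma$, this is the class of $\Tr_\Sigma x$.

We compute $\Theta(M)$ on this class. Since $\psi-1=\psi(1-\varphi)$ on power series, we can take $P=0$ in Proposition \ref{square}. The kernel is $(\R_{\sigma_n}^+\mathbf e_\delta)^{\Sigma,\psi=1}$, and $1-\varphi\psi$ is an isomorphism of presentations from it onto $(\R^+_{\sigma_n}\mathbf e_\delta)^{\Sigma,\psi=0}$. The image of $\Tr_\Sigma x$ is
$$\Tr_\Sigma\big((1+\pi)^{-1}\varphi^n(\delta(p)^{-n}\mathbf e_\delta)\big).$$
For large $n$ and for $n=\infty$, the operator $1-U_n$ is injective on $\R^+_\sigma\mathbf e_\delta$, and $\mathbf e_\delta$ is a basis of its cokernel. On these cokernels, $\alpha_n$ sends our class to $\delta(p)^{-n}\mathbf e_\delta$. The stabilizations $(1-U_n,\mathbf e_\delta)$ give maps $\beta_n$ which fix $\mathbf e_\delta$. Finally $\mathbf e_\delta=\varphi(\delta(p)^{-1}\mathbf e_\delta)$, so $\Phi_\infty$ sends $\mathbf e_\delta$ to $\delta(p)^{-1}\mathbf e_\delta$. Hence every term of the sequence in Proposition \ref{limit} sends our class to $\mathbf e_\delta$.
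\end{proof}

\section{Verification of the de Rham condition}

For a de Rham $(\varphi,\Gamma)$-module $M$ over $\R_L$, put
$$r(M)=\varepsilon_{L,\zeta}(M)/\varepsilon^{\dR}_{L,\zeta}(M)\in\Qpb^\times .$$
This is unchanged when $L$ is enlarged. By \cite[Lemma 3.7]{Na17a}, $\varepsilon^{\dR}$ is multiplicative in exact sequences, and so is $r$. By Proposition \ref{rankone} and the main theorem of \cite{Na17a}, $r=1$ in rank one. We shall show that $r=1$ always.

\subsection{Reduction to induced characters}
The following lemma plays the role that the main theorem of \cite{IN23} plays for cyclotomic deformations.

\begin{lemma}\label{weil}
The function $r$ factors through a homomorphism on the Grothendieck group of smooth $\Qpb$-representations $W$ of the Weil group of $\Qp$. For each $W$ there is an integer $n$ such that $r(W\otimes\mathrm{unr}(z))=r(W)z^n$ for all $z\in\Qpb^\times$.
\end{lemma}

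\begin{proof}
By \cite{Ber08}, the exact category of de Rham modules is equivalent to that of filtered $(\varphi,N,G_{\Qp})$-modules. Let $(D,\mathrm{Fil})$ be one, and let $i$ be maximal with $\mathrm{Fil}^i\neq0$. Choose a non-zero linear form $\ell$ on $\mathrm{Fil}^i$. Define $\mathrm{Fil}'$ by replacing $\mathrm{Fil}^i$ by $\ker\ell$. On the sum $D\oplus L$ of $D$ and the unit object, take the filtration which is $\mathrm{Fil}^j\oplus L$ for $j<i$, the graph of $\ell$ for $j=i$, and $0$ for $j>i$. This object has the subobject $(D,\mathrm{Fil}')$ with a quotient of rank one. It also has a subobject of rank one with the quotient $(D,\mathrm{Fil})$. So $r(D,\mathrm{Fil}')=r(D,\mathrm{Fil})$.

Such steps lead from any filtration to the filtration with a single jump in any sufficiently low degree. Hence $r$ depends only on the Weil--Deligne representation, and it is multiplicative in exact sequences of these. Filtering by the kernels of the powers of $N$ gives the first assertion.

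For the second we may assume that $W$ is irreducible of dimension $>1$, so that it has no inertia invariants. Take $M$ with Weil representation $W$ and with $\mathrm{Fil}^0=0$. For all unramified twists $M_z$ of $M$, we have $\Dcris(M_z)=\Dcris(M_z^*)=0$. So $\varepsilon^{\dR}(M_z)$ is given by the isomorphism $\exp:\DdR(M_z)\to\HH^1(M_z)$ and by a local constant which is a monomial in $z$. The exponential map exists in affinoid families, and it commutes with specialization by \cite[Proposition 2.23]{Na17a}. Thus $r(M_z)$ is an invertible analytic function on $\mathbb G_m^{\mathrm{an}}$. Every such function is a monomial.
\end{proof}

For a finite extension $K$ of $\Qp$ and a smooth character $w$ of $K^\times$, put $r_K(w)=r(\Ind_K^{\Qp}w)$. By Lemma \ref{weil}, there is $n(w)\in\Z$ such that
\begin{equation}\label{unr}
r_K(w\cdot\mathrm{unr}(z))=r_K(w)z^{n(w)} .
\end{equation}
The virtual Weil representations of dimension zero are generated by the elements $\Ind_K^{\Qp}(w-w')$ (\cite{De73}, \cite[(2.3.1)]{Ta79}). So Theorem \ref{main} (4) follows from the next proposition.

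\begin{prop}\label{induced}
For each $K$, the number $r_K(w)$ does not depend on $w$.
\end{prop}

We prove this by showing that $r$ extends to a meromorphic function on a curve of characters.

\subsection{The explicit reciprocity law}
Put $d=[K:\Qp]$. Let $\varpi$ be a uniformizer of $K$, let $q$ be the order of the residue field, and let $b$ be the power of $\varpi$ which generates the different. Put $\psi_K=\psi_\zeta\circ\Tr_{K/\Qp}$, where $\psi_\zeta(p^{-n})=\zeta_{p^n}$. We assume that $L$ contains all conjugates of $K$.

Let $\GG$ be a Lubin--Tate group for $\varpi$, with character $\kappa:G_K\to\OO_K^\times$ and invariant derivation $\partial=d/d\log_\GG$. Fix a generator $\xi=(\xi_m)$ of its Tate module, and put $K_m=K(\xi_m)$. Let $t_\varpi\in\BdR^+$ be the period of $\xi$, and $t$ the period of $\zeta$. By Cartier duality there is a homomorphism $H(X)=\Omega X+\cdots$ from $\GG$ to $\widehat{\mathbb G}_m$ over $\OO_{\Cp}$ such that
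$$1+H([x]\xi_m)=\psi_K\big(x/(b\varpi^m)\big)\qquad(x\in\OO_K).$$
It generates the Tate module of the dual group. In the appendix we prove that
\begin{equation}\label{period}
\theta(t/t_\varpi)=b\,\Omega ,
\end{equation}
where $\theta:\BdR^+\to\Cp$ is the projection. We use the following two results.

\emph{Fourier theory} \cite[\S\S2--4]{ST01}. The locally $K$-analytic characters of $\OO_K$ form a smooth rigid group $\mathfrak X$ over $K$. The map $z\mapsto(x\mapsto1+H([x]z))$ identifies the open unit disc with $\mathfrak X_{\Cp}$, and $\mathfrak X$ is an increasing union of affinoid subgroups which become closed discs over $\Cp$. The formula $F(z)=\int(1+H([x]z))\,\mu(x)$ identifies locally $K$-analytic distributions $\mu$ with analytic functions $F$ on the disc. Under it, $\partial$ corresponds to multiplication by $\Omega x$.

\emph{Kato's reciprocity law} (\cite[Chapter II, Theorem 2.1.7]{Ka93a}; see also \cite{SV16}, \cite{SaV24}). Let $u\in\varprojlim\OO_{K_m}^\times$ have Coleman series $g_u$, and put $F=\log g_u$. For $k,m\ge1$, twist the Kummer classes of $u$ by $\xi^{\otimes-k}$ and project to $\HH^1(K_m,K(\kappa^{-k})(1))$. Up to a universal sign, the dual exponential of this class is
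\begin{equation}\label{kato}
\frac{\varpi^{-mk}}{(k-1)!}\,(\partial^kF)(\xi_m)\cdot t_\varpi^kt^{-1}\otimes\xi^{\otimes-k}\otimes\zeta .
\end{equation}

For a character $\eta:\OO_K^\times\to L^\times$, let $V_\eta=L\mathbf e_\eta$ be the representation $\eta\circ\kappa$ of $G_K$. By Shapiro's lemma, $u$ gives classes $z_u(\eta)\in\HH^1(K,V_\eta^*)$, which are defined for families of characters too. For $\eta\ne1$ these classes span $\HH^1(K,V^*_\eta)$ as $u$ varies. This follows by descent from the Iwasawa cohomology of $\Zp(1)$: its $\HH^2$, and the quotient of its $\HH^1$ by the units, are $\Zp$ with trivial action, so they do not contribute at $\eta$. Let $\mu$ correspond to $F=\log g_u$, and put $\mu(\eta)=\int_{\OO_K^\times}\eta\,\mu$ for locally $K$-analytic $\eta$.

We call $\eta$ \emph{classical} if $\eta(x)=\omega(x)x^k$ with $\omega$ of finite order and $k>d$. Let $m$ be the exponent of the conductor of $\omega$. If $m\ge1$, put
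$$G(\omega)=\sum_{a\in(\OO_K/\varpi^m)^\times}\omega(a)^{-1}\psi_K\big(a/(b\varpi^m)\big),\qquad E(\eta)=1 .$$
If $m=0$, put $G(\omega)=1$ and $E(\eta)=(1-\varpi^{-k})/(1-\varpi^k/q)$. In both cases put
$$c(\eta)=E(\eta)\,G(\omega)\,\varpi^{-mk}\,\Omega^k/(k-1)! .$$

For classical $\eta$, the representation $V_\eta$ is de Rham. We have $\DdR(V_\eta)=\bigoplus_\tau D_\tau$, where $\tau$ runs over the embeddings of $K$ in $L$ and $D_\tau=(\BdR\otimes_{K,\tau}V_\eta)^{G_K}$. The Hodge--Tate weight is $k$ at $\tau=\id$ and $0$ elsewhere. The line $D_{\id}$ has a basis $y=y_0t_\varpi^{-k}\mathbf e_\eta$ with $y_0\in\Qpb\otimes_KL$. We write $\ev$ for the maps $x\otimes l\mapsto\theta(x)l$ with values in $\Cp$.

\begin{lemma}\label{pairing}
For classical $\eta$, we have $\langle\exp(y),z_u(\eta)\rangle=\pm c(\eta)\ev(y_0)\,\mu(\eta)$, with a universal sign.
\end{lemma}

\begin{proof}
Put $m'=\max(m,1)$. The class $z_u(\eta)$ is a corestriction from $K_{m'}$, and $\exp^*$ turns corestriction into trace. By (\ref{kato}), the pairing is $\pm\ev(y_0)\varpi^{-m'k}/(k-1)!$ times
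$$\sum_{a\in(\OO_K/\varpi^{m'})^\times}\omega(a)^{-1}\partial^kF([a]\xi_{m'})
=\Omega^k\int_{\OO_K}x^k\sum_a\omega(a)^{-1}\psi_K\big(ax/(b\varpi^{m'})\big)\,\mu(x).$$
If $m\ge1$, the inner sum is $G(\omega)\omega(x)$ for units $x$ and $0$ otherwise. This gives the formula.

Let $m=0$. The norm relation for $g_u$ gives $\sum_{z\in\GG[\varpi]}\partial^kF(z)=\varpi^k\partial^kF(0)$. So the left hand side above is $(\varpi^k-1)\partial^kF(0)$. The same relation says that $q\int_{\varpi\OO_K}x^k\mu=\varpi^k\int_{\OO_K}x^k\mu$. Hence $\Omega^k\mu(\eta)=(1-\varpi^k/q)\partial^kF(0)$, and the formula follows.
\end{proof}

Put $M_\eta=\Drig(\Ind_K^{\Qp}V_\eta)$. Its cohomology and its Bloch--Kato maps are those of $V_\eta$, by Shapiro's lemma and \cite[Proposition 2.26]{Na17a}. Extend each $\tau$ to an element $g_\tau\in G_{\Qp}$, with $g_{\id}=1$. The vectors $g_\tau\otimes\mathbf e_\eta$, in a fixed order, give a basis of $\det\Ind V_\eta$. By \cite[Lemma 3.1]{Na17a}, $\LL_L(M_\eta)$ lies in $\widehat{\mathbb Q}_p^{\mathrm{ur}}\otimes\det\Ind V_\eta$ and generates it. So this basis gives an injection $\ev:\LL_L(M_\eta)\to\Cp$, which is also defined in families.

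For classical $\eta$, only $\HH^1(K,V_\eta)$ is non-zero, and there is an exact sequence
$$0\to D_{\id}\xrightarrow{\exp}\HH^1(K,V_\eta)\xrightarrow{\exp^*}\bigoplus_{\tau\ne\id}D_\tau\to0 .$$
Let $\Theta^{\dR}:\det\HH^1(K,V_\eta)\to\LL_L(M_\eta)$ be the map which corresponds to $\varepsilon^{\dR}_{L,\zeta}(M_\eta)$. Put $\ell_{\id}(x)=\langle x,z_u(\eta)\rangle$. For $\tau\ne\id$, put $\ell_\tau(x)=\ev(g_\tau c)$, where $c\,\mathbf e_\eta$ is the $\tau$-component of $\exp^*(x)$.

\begin{prop}\label{formula}
There is $C\in\Cp^\times$ such that, for all classical $\eta$ and all $x_1,\dots,x_d\in\HH^1(K,V_\eta)$,
$$\mu(\eta)\ev\Theta^{\dR}(x_1\wedge\dots\wedge x_d)=C\det(\ell_\tau(x_j))_{\tau,j}.$$
\end{prop}

\begin{proof}
Both sides are alternating, so we may take $x_1=\exp(y)$. Put $D=\det(\ell_\tau(x_j))_{\tau\ne\id,\,j>1}$. By Lemma \ref{pairing}, the determinant on the right is $\pm c(\eta)\ev(y_0)\mu(\eta)D$.

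We now unwind the definition of $\varepsilon^{\dR}$ in \cite[\S3.3]{Na17a}. The gamma factor is $1/(k-1)!$. As $k>d$, the map $1-\varphi$ is invertible on $\Dcris(M_\eta)$ and on $\Dcris(M_\eta^*)$. These terms therefore split off from the fundamental exact sequence as acyclic complexes. Exactly as in rank one \cite[Proposition 4.16]{Na17a}, they contribute
$$\det(1-\varphi|\Dcris(M_\eta))/\det(1-\varphi|\Dcris(M^*_\eta))=E(\eta).$$
Thus, with a sign depending only on $d$,
$$\Theta^{\dR}(x_1\wedge\dots\wedge x_d)=\pm\frac{E(\eta)}{(k-1)!}\,\varepsilon(W(M_\eta),\zeta)\;t^k\;y\wedge\exp^*(x_2)\wedge\dots\wedge\exp^*(x_d).$$
We have $W(M_\eta)=\Ind w_\eta$, where $w_\eta|_{\OO_K^\times}=\omega$ and $w_\eta(\varpi)=\varpi^{-k}$. Local constants are inductive in degree zero. So Tate's formula for characters \cite[\S3]{Ta79} gives
$$\ev\varepsilon(W(M_\eta),\zeta)=C'\,w_\eta(b\varpi^m)\,G(\omega)=C'\,b^{-k}\varpi^{-mk}G(\omega),$$
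where $C'\neq0$ depends only on $K$ and $\zeta$.

An element of $\DdR(V_\eta)$ corresponds to the sum of its translates by the $g_\tau$ in $\BdR\otimes\Ind V_\eta$. After the multiplication map $\BdR\otimes L\to\BdR$, an element of $D_\tau$ has a non-zero coordinate only at $g_\tau\otimes\mathbf e_\eta$. Hence, by (\ref{period}),
$$\ev\big(t^k\,y\wedge\exp^*(x_2)\wedge\dots\wedge\exp^*(x_d)\big)=\theta(t/t_\varpi)^k\ev(y_0)D=(b\Omega)^k\ev(y_0)D .$$
The powers of $b$ cancel, and we get $\ev\Theta^{\dR}(x_1\wedge\dots\wedge x_d)=\pm C'c(\eta)\ev(y_0)D$.
\end{proof}

\begin{lemma}\label{sen}
Let $A$ be an $L$-affinoid algebra and $\eta:\OO_K^\times\to A^\times$ a locally $K$-analytic character. There are $A$-linear maps $\ell_\tau:\HH^1(K,A\mathbf e_\eta)\to\Cp\widehat\otimes_LA$ which specialize to the above forms at all classical points.
\end{lemma}

\begin{proof}
For $\tau=\id$, use the cup product with $z_u$. Let $\tau\neq\id$, and put $A_\tau=\Cp\widehat\otimes_{K,\tau}A$. The character $\kappa$ has weight $0$ at $\tau$. So $\log\kappa(g)=g(c)-c$ for some $c\in\Cp\otimes_{K,\tau}L$ \cite[Appendix to Chapter III]{Se68}. Near $1$ we have $\eta(x)=\exp(s\log x)$ with $s\in A$. Choose $c_0\in\Qpb\otimes_{K,\tau}L$ close to $c$. Then $\exp(-s(c-c_0))\mathbf e_\eta$ is a basis of $A_\tau\mathbf e_\eta$ fixed by an open subgroup of $G_K$.

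By Galois descent, $N_\tau=(A_\tau\mathbf e_\eta)^{G_K}$ is an invertible $A$-module which generates $A_\tau\mathbf e_\eta$. By Tate's theorem \cite{Ta67}, cup product with $\log\chi$ identifies $N_\tau$ with $\HH^1(K,A_\tau\mathbf e_\eta)$. We obtain a map $\HH^1(K,A\mathbf e_\eta)\to N_\tau$. At a classical point it is the $\tau$-component of $\exp^*$ modulo $t$, up to a universal sign \cite[Chapter II, Theorem 1.4.1]{Ka93a}. Compose it with $g_\tau\otimes\id$.
\end{proof}

\subsection{Proof of Proposition \ref{induced}}
Let $\omega$ be a character of $\OO_K^\times$ of finite order, extended by $\omega(\varpi)=1$. By (\ref{unr}), we must show that $n(\omega)=0$ and $r_K(\omega)=r_K(1)$.

The group of roots of unity of $K$ is cyclic. So we can choose $k,j>d$ such that $\omega(x)x^k=x^j$ on this group. Choose $N$ with $p^N\log\OO_K^\times\subseteq\OO_K$. For $\beta\in\mathfrak X$, put
$$\eta_\beta(x)=x^j\beta(p^N\log x).$$
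The character $\omega(x)x^{k-j}$ factors through the open subgroup $p^N\log\OO_K^\times$ of $\OO_K$, and it extends to a locally $K$-analytic character of $\OO_K$. Thus both $\omega(x)x^k$ and $x^j$ occur among the $\eta_\beta$. Choose an affinoid subgroup $\mathfrak U=\mathrm{Max}(A)$ of $\mathfrak X_L$ which contains the two corresponding points and becomes a closed disc over $\Cp$. Let $\mathcal S\subset\mathfrak U(\Qpb)$ be the set of $\beta$ for which $\eta_\beta$ is classical.

Let $i>0$ be divisible by $q-1$ and by a large power of $p$. Then $\beta_i(x)=\exp(ip^{-N}x)$ lies in $\mathfrak U$, and $\eta_{\beta\beta_i}(x)=\eta_\beta(x)x^i$. In particular $\mathcal S$ is infinite.

\emph{Claim.} There is a meromorphic function $\Xi$ on $\mathfrak U_{\Cp}$ with $\Xi(\beta)=r(M_{\eta_\beta})$ for all but finitely many $\beta\in\mathcal S$.

Since the classes $z_u(\eta)$ span, Lemma \ref{pairing} lets us choose $u$ so that the analytic function $\beta\mapsto\mu(\eta_\beta)$ is non-zero. Let $\eta$ be the universal character over $A$. Outside finitely many points, the cohomology of $A\mathbf e_\eta$ is locally free of rank $d$, concentrated in degree $1$, and commutes with specialization. It agrees with the cohomology of $M_\eta$ by \cite[Theorem 2.8]{Po13}. Choose linearly independent $x_1,\dots,x_d\in\HH^1(K,A\mathbf e_\eta)$. By Theorem \ref{main} (1), $\ev\Theta(x_1\wedge\dots\wedge x_d)$ is a non-zero meromorphic function. By Lemma \ref{sen}, $\det(\ell_\tau(x_h))_{\tau,h}$ is analytic. At almost all points of $\mathcal S$, Proposition \ref{formula} reads
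$$\mu(\eta_\beta)\ev\Theta(x_1\wedge\dots\wedge x_d)=C\,r(M_{\eta_\beta})\det(\ell_\tau(x_h)).$$
The left hand side has finitely many zeros, so the determinant is not identically zero. Dividing by it proves the claim.

Now take $\beta\in\mathfrak U$ with $\eta_\beta(x)=\omega(x)x^k$. By (\ref{unr}), for almost all $i$ as above,
$$\Xi(\beta\beta_i)=r_K(\omega)\,\varpi^{-(k+i)n(\omega)}.$$
In particular $\Xi\neq0$. After replacing $\beta$ by some $\beta\beta_i$, we may assume that $\Xi$ has neither a zero nor a pole at $\beta$. Let $i$ tend to $+\infty$ in $\mathbb R$ and to $0$ in $\Zp$. The left hand side tends to $\Xi(\beta)$, which forces $n(\omega)=0$. Then $\Xi$ takes the value $r_K(\omega)$ at infinitely many points of a closed disc, so it is constant. The same argument at the character $x^j$ shows that this constant is $r_K(1)$. This proves Proposition \ref{induced} and completes the proof of Theorem \ref{main}. \qed

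\section{Uniqueness and duality}

In this section all rings are commutative, and we work with graded lines through Lemma \ref{line}. We use the following known results.
\begin{itemize}
\item[(a)] A $(\varphi,\Gamma)$-module over $\R_L$ has a filtration with pure graded pieces \cite{Ke08}. After enlarging $L$, each piece is an unramified twist of some $\Drig(V)$.
\item[(b)] The framed deformation ring of any residual representation of $G_{\Qp}$ is reduced and flat over $\Zp$ \cite{BIP23a}. The crystalline points are Zariski dense in its rigid generic fibre \cite{BIP23b}.
\item[(c)] Pseudoaffinoid algebras are noetherian and Jacobson, and their residue fields at maximal ideals are local fields \cite[Appendix A]{JN19}. Each is a quotient of some $S\langle X_1,\dots,X_n\rangle$, where $S=\Zp[[u]]\langle p^N/u\rangle[1/u]$ (see \cite[\S2.1]{Bel24}).
\item[(d)] Tate duality holds for $(\varphi,\Gamma)$-modules over pseudoaffinoid algebras in which $2$ is invertible (\cite{KPX14}, \cite{Bel24}).
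\end{itemize}

\subsection{A rigidity statement}

\begin{prop}\label{rigid}
Let $A$ run over the $\Qp$-affinoid algebras, or over the pseudoaffinoid algebras in which $2$ is invertible. Let $\nu(M)\in A^\times$ be attached to each $(\varphi,\Gamma)$-module $M$ over $\R_A$, compatibly with base change and multiplicatively in exact sequences. If $\nu=1$ on crystalline modules of rank one, then $\nu=1$.
\end{prop}

For affinoids one could replace Steps 2 and 3 below by Mikami's theorem that the analytic Emerton--Gee stack is a normal Artin stack \cite{Mi26}. Step 2 is a convergent deformation argument of the same kind as his.

\begin{proof}
\emph{Step 1: $A=L$.} A crystalline module becomes a successive extension of crystalline modules of rank one after enlarging $L$. So $\nu=1$ on it. For fixed $z$, the values $\nu(\Drig(V)\otimes\mathrm{unr}(z))$ form an analytic function on each framed deformation space. By (b) this function is $1$. By (a), $\nu=1$ on all modules over $\R_L$.

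\emph{Step 2: $\HH^2(\End M)=0$.} Write $A=B/(f_1,\dots,f_s)$ with $B=S\langle X_1,\dots,X_n\rangle$. If $A$ is affinoid, take $S=\Qp$ and $u=p$. Put $B_h=B\langle f_1/u^h,\dots,f_s/u^h\rangle$. This is a rational localization of $B$ which surjects onto $A$. It is regular and flat over $\Zp$. By (c), its maximal ideals of residue characteristic $0$ have intersection zero. So $\nu=1$ over $B_h$ by Step 1, and it suffices to lift $M$ to some $B_h$.

Fix $h_0$. By the open mapping theorem, there is a constant $C$ such that
\begin{equation}\label{small}
|x|_{B_h}\le C|u|^h|x|_{B_{h_0}}\qquad\text{for } x\in\ker(B_{h_0}\to A),\ h\ge h_0 .
\end{equation}
Let $I=[\rho,\sigma]$, where $\sigma=\rho^{1/p}$ is a rational power of $|u|$ close to $1$. By Galois descent we may work with the projective module $M^{I,\Sigma}$ over $\R_A^{I,\Sigma}$. By (\ref{small}), idempotents and isomorphisms lift to $B_h$ for large $h$. So we can lift this module to some $\widetilde M$, and lift $\gamma$ and $\varphi$ to semilinear maps $\tilde\gamma$ on $\widetilde M$ and $\tilde\varphi:\widetilde M^\rho\to\widetilde M^\sigma$ with invertible linearizations. Then $\tilde\gamma\tilde\varphi=(1+D)\tilde\varphi\tilde\gamma$, where $D\in\End(\widetilde M^\sigma)$ vanishes over $A$. The maps $(1+X)\tilde\gamma$ and $(1+Y)\tilde\varphi$ commute if and only if
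$$(1+X)(1+\tilde\gamma Y)(1+D)=(1+Y)(1+\tilde\varphi X),$$
where $\tilde\gamma,\tilde\varphi$ act on endomorphisms by conjugation. This equation has the form
$$(\tilde\varphi-1)X+(1-\tilde\gamma)Y=D+(\text{terms of degree}\ge2\text{ in }X,Y,D).$$

Over $A$, the left hand side is the last differential of $C^I_\varphi(\End M)$. It is surjective, so it has a bounded section. Lift this section to $B_h$. By (\ref{small}), as $h$ grows the lift stays bounded, its failure to be a section tends to $0$, and $D$ tends to $0$. For large $h$, successive approximation therefore gives a solution $(X,Y)$ which vanishes over $A$.

Over $A$, the operators $\gamma^{m_n}$ tend to $1$ in norm. So for one large $n$, and then for large $h$, the corrected operator satisfies $\|\tilde\gamma^{m_n}-1\|<1$. It therefore extends to a continuous action of $\Gamma/\Sigma$. Gluing the Frobenius pullbacks of $\widetilde M$ gives the required lift of $M$.

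\emph{Step 3: the general case.} Let $x$ be a maximal ideal of $A$, with residue field $k$. It suffices to prove $\nu(M)=1$ in a rational neighbourhood of $x$. We let $\delta$ run over the uncountable set of continuous characters $\Gamma/\Gamma_{\mathrm{tor}}\to k^\times$, and ``almost all'' means all but countably many.

Let $N$ be a $(\varphi,\Gamma)$-module over $\R_k$. Then $\HH^2(N(\delta))=\HH^0(N(\delta))=0$ for almost all $\delta$. Indeed, the cokernel of $\psi-1:N^{[\sigma^p,\sigma]}\to N^{\sigma^p}$ is finite dimensional by (\ref{split}). If $\HH^2(N(\delta))\ne0$, then $\delta^{-1}$ occurs in this cokernel for some $\sigma$ in a fixed sequence tending to $1$. The statement for $\HH^0$ follows by (d).

Next, a non-zero map $f:N\to N'$ induces a non-zero map $\HH^1(N(\delta))\to\HH^1(N'(\delta))$ for almost all $\delta$. To see this, note that the $\R^I_k$ are principal ideal domains. So the kernel, the image and the torsion-free quotient of the cokernel are $(\varphi,\Gamma)$-modules. The torsion of the cokernel is finite dimensional on each $I$. Hence $\HH^2(\ker f(\delta))=\HH^0(\mathrm{coker}f(\delta))=0$ for almost all $\delta$. The image of our map is then $\HH^1(\mathrm{im}f(\delta))$. This is non-zero, because the Euler characteristic is minus the rank by Theorem \ref{main} and Lemma \ref{line}.

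Apply this to the duals of the maps in the finite dimensional space $\Hom(M_x,M_x(1))$. We find characters $\delta_1,\dots,\delta_l$ and classes $c_i\in\Ext^1(M_x,\R_k(\delta_i))$ with the following properties.
\begin{itemize}
\item Every non-zero $f:M_x\to M_x(1)$ has $f^*(c_i(1))\ne0$ for some $i$.
\item The groups $\Hom(\R_k(\delta_i),M_x(1))$, $\Hom(M_x,\R_k(\delta_i)(1))$ and $\HH^2(M_x^\vee(\delta_i))$ vanish.
\end{itemize}
After shrinking around $x$, the $\delta_i$ lift to $A$. So do the $c_i$, by the vanishing of $\HH^2$. We obtain an extension
$$0\to E\to N\to M\to0,\qquad E=\bigoplus_i\R_A(\delta_i).$$

We claim that $\Hom(N_x,N_x(1))=0$. We have $\Hom(E_x,E_x(1))=0$, because the $\delta_i$ are trivial on $\Gamma_{\mathrm{tor}}$ and $-1\ne1$ in $k$. So any map $N_x\to N_x(1)$ kills $E_x$. The induced map $M_x\to M_x(1)$ lifts to $N_x(1)$. Hence it pulls back each $c_i(1)$ to zero, and so it vanishes. What remains is a map $M_x\to E_x(1)$, which is zero.

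By (d), $\HH^2(\End N)$ and $\HH^2(\End E)$ vanish at $x$, hence near $x$. Step 2 gives $\nu(N)=\nu(E)=1$ there, and so $\nu(M)=1$.
\end{proof}

\subsection{Proof of Theorem \ref{second}}
For one fixed $\zeta$, Theorem \ref{main} and Lemma \ref{line} give a system satisfying (i), (ii), (vi). Define it for the other bases by (iii). Then (vi) still holds, by \cite[Remark 3.5]{Na17a}. Uniqueness follows by applying Proposition \ref{rigid} to the ratio of two systems. The duality isomorphisms are compatible with base change and exact sequences. So the ratio of the two sides of (iv) is also a system $\nu$ as in Proposition \ref{rigid}. It is $1$ on de Rham modules by \cite[Lemma 3.7]{Na17a}, hence everywhere. This proves (1), and also the part of (2) which concerns affinoids.

Now let $(\Lambda,T)$ be a pair of Kato's type. Each quotient $\Lambda/\mathfrak m^n$ is a finite Banach ring, and the Herr complex of Fontaine's module $\mathbf D(T/\mathfrak m^n)$ computes the Galois cohomology. By Theorem \ref{main} and Lemma \ref{line}, we get compatible trivializations of $\Delta_\Lambda(T)/\mathfrak m^n$. Let $\varepsilon_{\Lambda,\zeta}(T)$ be their limit, and use (iii) for the other bases. Conditions (i), (ii), (iii) hold.

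We check (v) first for $\OO_L\to L$. By \cite{CC98}, the module $\mathbf D^\dagger(T)$ is a free $(\varphi,\Gamma)$-module over the Robba ring of the Banach ring $\OO_L$. Its base changes to $\OO_L/p^n$ and to $L$ are $\mathbf D(T/p^n)$ and $\Drig(T[1/p])$. These base changes induce the comparison isomorphisms on cohomology (\cite{Li08}, \cite{Po13}). A basis of $\mathbf D^\dagger(T)$ as in Lemma \ref{line} shows that they induce the comparison of the lines $\LL$ too. So (v) follows from Theorem \ref{main} (1) in this case.

In general we may assume that $\Lambda$ is local, and then by (i) that it is a framed deformation ring. Its generic fibre is reduced by (b), so (v) can be checked at classical points, where we have just proved it. Finally, by (b) such a ring embeds in a product of rings $\OO_L$. So (iv) and uniqueness for $(\Lambda,T)$ follow, through (i) and (v), from the same statements over the fields $L$. \qed

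\section{Appendix: A relation between Lubin--Tate periods}

We prove (\ref{period}). The relation is a form of the Legendre relation for $\GG$ and its dual. We include a proof because we need the exact constant.

Let $S$ be the $\OO_K$-subalgebra of $\BdR^+/t^2$ generated by the image of $\mathbf A_{\mathrm{inf}}$. It surjects onto $\OO_{\Cp}$, and the kernel is a bounded submodule of $t\Cp$. Lift $H$ to $\widetilde H=\widetilde\Omega X+\cdots\in S[[X]]$. Since $\log(1+H)=\Omega\log_\GG$, we can write
$$\log(1+\widetilde H)=\widetilde\Omega\log_\GG+\,t\,h,\qquad h\in X\Cp[[X]].$$
The series $\widetilde H$ is a homomorphism modulo $t$. So $h$ is a quasi-logarithm: both $h'$ and $h(X+_\GG Y)-h(X)-h(Y)$ have bounded coefficients.

For $a\in\OO_K$, let $v_n\in\GG[p^n]$ be the point $a\xi/p^n$, and lift it to $\hat v_n\in S$. By the definition of the periods, $p^n\log_\GG(\hat v_n)$ tends to $at_\varpi$. Since $1+\widetilde H(\hat v_n)$ lifts $\zeta_{p^n}^{\Tr(a/b)}$, the sequence $p^n\log(1+\widetilde H(\hat v_n))$ tends to $\Tr(a/b)\,t$. Therefore
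\begin{equation}\label{legendre}
\Tr_{K/\Qp}(a/b)=a\,\Omega\,\theta(t_\varpi/t)+P_h(a),\qquad P_h(a):=\lim_np^nh(v_n).
\end{equation}
The limit $P_h$ exists for every quasi-logarithm, and it vanishes if $h$ is bounded. It is a $\Zp$-linear map $\OO_K\to\Cp$, hence a unique $\Cp$-linear combination of the embeddings of $K$.

We claim that the coefficient $c$ of the inclusion is zero. The module of quasi-logarithms modulo bounded series commutes with base change from $\OO_K$ to $\OO_{\Cp}$ \cite[\S5.3]{Kz81}. So we may assume $h\in K[[X]]$. Then $gP_h(a)=P_h(\kappa(g)a)$ for $g\in G_K$, which gives $g(c)=\kappa(g)c$. Since $\kappa$ has non-zero Hodge--Tate weight at the inclusion, $c=0$ by \cite{Ta67}. Comparing the coefficients of the inclusion in (\ref{legendre}), we get $b^{-1}=\Omega\,\theta(t_\varpi/t)$. \qed

\end{document}
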